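\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Gal}{\textnormal{Gal}}
\newcommand{\Aut}{\textnormal{Aut}}
\newcommand{\Nm}{\textnormal{Nm}}
\newcommand{\disc}{\textnormal{disc}}
\newcommand{\vol}{\textnormal{vol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Polynomials of Bounded Height and Imprimitive Galois Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a transitive group $G\subset S_n$, we prove that there are $O(H^{m(G)+\epsilon})$ monic integer polynomials of degree $n$, height at most $H$ and Galois group $G$, where $m(G)$ is the largest degree of a primitive step of $G$. The exponent is sharp for every iterated wreath product of symmetric groups. For example, in each degree $2^l\ge 2$ there are $H^{2+o(1)}$ irreducible monic polynomials whose roots are constructible by ruler and compass. If $n$ is composite with least prime factor $p$ and $n\ne p^2$, we show that the number with imprimitive Galois group is asymptotic to $c_nH^{n/p}(\log H)^{p-1}$. The estimate behind these results also determines the growth exponent of the number of points of fixed degree and bounded height in projective space, in all degrees and dimensions and over every number field.
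\end{abstract}

\section{Introduction}

Let $n\ge 2$, and write $\|f\|$ for the largest absolute value of a coefficient of a polynomial $f$. A basic problem in enumerative Galois theory, going back to van der Waerden \cite{vdW}, is to find how often each permutation group occurs as a Galois group. For a transitive subgroup $G\subset S_n$, taken up to conjugacy, put
\[
P(G;H)=\#\{f\in\Z[x]\text{ monic of degree }n \mid \Gal(f)=G,\ \|f\|\le H\}\,.
\]
Hilbert's irreducibility theorem gives $P(S_n;H)\sim(2H)^n$, and Bhargava \cite{Bha} proved that $P(G;H)\ll H^{n-1}$ for all other $G$. The true growth exponent has been found for few groups. Sharp results include:
\begin{itemize}
\item $P(D_4;H)\asymp H^2(\log H)^2$, by Chow--Dietmann \cite{CD},
\item $P(A_3;H)=H^{1+o(1)}$, with the upper bound due to Xiao \cite{Xiao},
\item asymptotic formulas, for the Weil height, for algebraic numbers of degree $rm$ whose field has a subfield of degree $r$, when $m$ is large in terms of $r$, by Widmer \cite{Wid11}.
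\end{itemize}
Upper bounds depending on $G$ were given by Dietmann \cite{Die}, Lemke Oliver--Thorne \cite{LOT} and Bhargava \cite{Bha}.

This paper concerns imprimitive groups. Suppose that $G$ preserves a partition into $r$ blocks of size $m$. Then $f$ is the norm of a monic polynomial of degree $m$ over a field of degree $r$. Widmer \cite{Wid11} views the coefficients of that polynomial as a point of degree $r$, and Schmidt's bound \cite{Sch93} for the number of such points gives
\begin{equation}\label{eq:old}
P(G;H)\ll H^{r+m}\,.
\end{equation}
In particular, $O(H^{n/2+2})$ polynomials have imprimitive Galois group. The exponent in \eqref{eq:old} is never below $2\sqrt n$, however many block systems $G$ has.

We replace the sum $r+m$ by a maximum, and we do so at all levels of the block structure at once. If $G_1$ is a point stabilizer, define
\[
m(G)=\max\{[U':U] \mid G_1\le U<U'\le G,\ U\text{ maximal in }U'\}\,.
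\]

\begin{theorem}\label{thm:intro}
For every transitive subgroup $G\subset S_n$ and every $\epsilon>0$,
\[
P(G;H)\ll_{n,\epsilon}H^{m(G)+\epsilon}\,.
\]
If the polynomials are not required to be monic, the bound is $H^{m(G)+1+\epsilon}$.
\end{theorem}

The proof is an induction on the degree. Counting polynomials one step at a time would add up the degrees of the steps. We therefore bound something larger: a high moment, over all fields $k$ and all adelic boxes, of the number of elements of $k$ in the box. A box with many elements can be shrunk a long way before it stops generating $k$, and few fields are generated by a small box. When the box stops generating, its elements lie in a subfield $F$. A product inequality of Clifford type then converts the count into the \emph{same} moment for $F$, so the exponent does not grow along the induction.

Sorting fields by the size of their smallest generator is an idea from the work of Schmidt, Gao and Widmer \cite{Sch95,Gao,Wid09}. Our product inequality is an elementary relative of the arithmetic Clifford theorem of Groenewegen \cite{Gro}. All the results below are unconditional.

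\subsection{Sharp Exponents}

We write iterated wreath products so that the leftmost factor acts on the smallest blocks.

\begin{corollary}\label{cor:wreath}
Let $m_1,\dots,m_l\ge2$, let $G=S_{m_1}\wr\cdots\wr S_{m_l}$ and let $m=\max m_i$. Then, for large $H$,
\[
H^{m}\ll P(G;H)\ll H^{m+\epsilon}\,.
\]
\end{corollary}

Thus the exponent depends neither on the order of the factors nor on their number. For solvable groups we obtain the following.

\begin{corollary}\label{cor:solvable}
Consider irreducible monic $f\in\Z[x]$ of degree $n\ge2$ with $\|f\|\le H$.
\begin{enumerate}
\item[(a)] If $n$ is a power of $2$, then $H^{2+o(1)}$ of them have roots constructible by ruler and compass.
\item[(b)] If $q$ is the largest prime power dividing $n$, then $O(H^{q+\epsilon})$ of them are solvable by radicals. The exponent is sharp for $n=6$ and $n=12$.
\end{enumerate}
\end{corollary}

\subsection{An Asymptotic Formula}

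Let $P^{\rm imp}_n(H)$ be the sum of $P(G;H)$ over the transitive imprimitive groups $G\subset S_n$. The method gives more than the exponent for this function.

\begin{theorem}\label{thm:asymp}
Let $n$ be composite with least prime factor $p$, and put $m=n/p$. Then $P_n^{\rm imp}(H)=H^{m+o(1)}$. If $n\ne p^2$, then
\[
P_n^{\rm imp}(H)\sim c_nH^{m}(\log H)^{p-1}\,,\qquad c_n=\gamma\sum_k\frac{\disc(k)^{-m/2}}{|\Aut(k)|}\,.
\]
The sum runs over the isomorphism classes of totally real fields of degree $p$ and converges, and
\[
\gamma=\frac1{m\,(p-1)!}\int\|\omega_1\cdots\omega_p\|^{-m}\,d\omega_1\cdots d\omega_p\,,
\]
where each $\omega_i$ ranges over the Euclidean unit sphere in the space of real polynomials of degree less than $m$, with its surface measure.
\end{theorem}

The result of Chow--Dietmann shows that the formula fails for $n=4$.

\subsection{Points of Fixed Degree}

The induction works over any number field $K$. Let $Z_K(n,N;H)$ be the number of $x\in\PP^N(\overline K)$ with $[K(x):K]=n$ whose multiplicative Weil height relative to $K(x)$ is at most $H$. Schmidt \cite{Sch93} proved that, for large $H$,
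\begin{equation}\label{eq:schmidt}
H^{\max(n,N)+1}\ll Z_K(n,N;H)\ll H^{n+N}\,.
\end{equation}
Asymptotic formulas are due to Schanuel \cite{Scha} for $n=1$, Masser--Vaaler \cite{MV} for $N=1$, Schmidt \cite{Sch95} for $n=2$ over $\Q$, Gao \cite{Gao} for $N>n$ over $\Q$, and Widmer \cite{Wid09} for $N$ large in terms of $n$. Guignard \cite{Gui} extended these results, and Widmer \cite{Wid16} treated integral points for $N$ large in terms of $n$. We show that the lower exponent in \eqref{eq:schmidt} is always the correct one.

\begin{corollary}\label{cor:schmidt}
For every number field $K$ and all $n,N\ge1$,
\[
Z_K(n,N;H)=H^{\max(n,N)+1+o(1)}\,.
\]
\end{corollary}

\subsection{Layout of the Paper}

Section \ref{sec:def} introduces boxes and states the moment bound, Theorem \ref{thm:main}. Section \ref{sec:lemmas} collects three estimates for boxes, and Section \ref{sec:proof} carries out the induction. Theorem \ref{thm:intro} and the corollaries are deduced in Section \ref{sec:cor}, and Theorem \ref{thm:asymp} is proved in Section \ref{sec:asymp}. Section \ref{sec:remarks} describes what is left open. The appendix compares exponents in small degrees.

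\section{Main Definitions and Statement of the Main Result}\label{sec:def}

All number fields lie in a fixed algebraic closure of $\Q$. For a place $v$ of a number field $k$, let $|\cdot|_v$ be the absolute value extending the usual real or $\ell$-adic absolute value on $\Q$, and let $d_v$ be the local degree over $\Q$. The product formula reads $\prod_v|x|_v^{d_v}=1$ for $x\in k^\times$.

\begin{definition}
A \textbf{box} on $k$ is a family $B=(B_v)$ of positive real numbers, almost all equal to $1$, with $B_v\in|k^\times|_v$ for finite $v$ and $B_v\in2^{\Z}$ for infinite $v$. We put
\[
|B|=\prod_vB_v^{d_v}\,,\qquad L(B)=\{x\in k : |x|_v\le B_v\text{ for all }v\}\,,\qquad h(B)=\#L(B)\,.
\]
The box is \textbf{effective} if $B_v\ge1$ for all $v$. It is \textbf{integral} if it is effective and $B_v=1$ for all finite $v$.
\end{definition}

Boxes are Arakelov divisors with discrete radii at infinity. They are multiplied and compared place by place, and $\one$ denotes the box with all radii equal to $1$. For $c\in2^\Z$, the box $cB$ is obtained by multiplying the radii at the infinite places by $c$. We write $|B|_{\rm fin}$ for the part of the product $|B|$ over the finite places.

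Let $F\subset k$ be a subfield and $A$ an effective box on $k$. We attach to $A$ two effective boxes on $F$. The first is its norm,
\[
(\Nm A)_u=\prod_{v\mid u}A_v^{[k_v:F_u]}\,.
\]
The second, $A_F$, is the largest box with $(A_F)_u\le A_v$ whenever $v\mid u$. They satisfy
\[
|\Nm A|=|A|\,,\qquad A_F\le\Nm A\,,\qquad L(A_F)=L(A)\cap F\,,
\]
and both are integral if $A$ is.

Now fix a base number field $K$.

\begin{definition}
For a finite extension $k/K$, let $m(k/K)$ be the largest degree $[F':F]$, where $K\subset F\subset F'\subset k$ and no field lies strictly between $F$ and $F'$. A box $B$ on $k$ is \textbf{generating} if it is effective and $K(L(B))=k$.
\end{definition}

We have $m(K/K)=1$, and $m(F/K)\le m(k/K)$ for $K\subset F\subset k$. If $\theta$ is a root of an irreducible polynomial over $\Q$ with Galois group $G$, then $m(\Q(\theta)/\Q)=m(G)$ by the Galois correspondence.

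We treat integral and rational points together by means of a parameter $\iota\in\{0,1\}$. When $\iota=0$, \textbf{admissible} means integral. When $\iota=1$, it means effective. For an integer $w\ge1$ define
\[
\Sigma_n(H)=\sum_{\substack{[k:K]=n\\ m(k/K)\le w}}\ \sum_{\substack{B\text{ admissible and generating on }k\\ |B|\le H}}h(B)^w\,.
\]

\begin{theorem}\label{thm:main}
For all $n,w\ge1$, $\iota\in\{0,1\}$, $\epsilon>0$ and $H\ge1$,
\[
\Sigma_n(H)\ll H^{w+\iota+\epsilon}\,.
\]
The implied constant depends only on $[K:\Q]$, $n$, $w$ and $\epsilon$.
\end{theorem}

\section{Technical Lemmas}\label{sec:lemmas}

In this section $k$ has degree $d$ over $\Q$. Implied constants depend only on $d$ and $\epsilon$, and not otherwise on $k$.

\begin{lemma}\label{lem:cover}
If $A\le B$ are boxes on $k$, then
\[
h(B)\ll\frac{|B|}{|A|}\,h(A)\,.
\]
In particular $h(2^jA)\ll2^{jd}h(A)$ for $j\ge0$, and $h(B)\ll|B|$ for effective $B$.
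\end{lemma}

\begin{proof}
The conditions at the finite places define fractional ideals $\mathfrak a\subset\mathfrak b$, of index $|B|_{\rm fin}/|A|_{\rm fin}$. At an infinite place $v$, the ball of radius $B_v$ in $k_v$ can be cut into $O((B_v/A_v)^{d_v})$ pieces of diameter at most $A_v$. Sort the elements of $L(B)$ by their class modulo $\mathfrak a$ and by the pieces in which they lie. There are $O(|B|/|A|)$ classes. Two elements of one class differ by an element of $L(A)$, so each class has at most $h(A)$ elements.

For the last claim take $A=\one$. The elements of $L(\one)$ are algebraic integers of bounded degree with bounded conjugates, so $h(\one)\ll1$.
\end{proof}

\begin{lemma}\label{lem:few}
Let $a\le H$ be a positive integer. There are $O(H^\epsilon)$ effective boxes $B$ on $k$ such that $|B|\le H$ and $|B|_{\rm fin}$ divides $a$. Consequently there are $O(H^{\iota+\epsilon})$ admissible boxes with $|B|\le H$.
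\end{lemma}

\begin{proof}
The finite part of an effective box corresponds to an integral ideal of norm $|B|_{\rm fin}$. The number of ideals of norm $b$ is at most the $d$-fold divisor function of $b$, which is $O(b^\epsilon)$, and $a$ has $O(H^\epsilon)$ divisors $b$. Each of the at most $d$ infinite radii is a power of $2$ between $1$ and $H$. For the second claim, take $a=1$ if $\iota=0$ and sum over $a\le H$ if $\iota=1$.
\end{proof}

The next lemma corresponds to the inequality $\dim|D|+\dim|D'|\le\dim|D+D'|$ for effective divisors on a curve.

\begin{lemma}\label{lem:product}
If $A$ and $B$ are effective boxes on $k$, then
\[
h(A)h(B)\ll|AB|^\epsilon\,h(AB)\,.
\]
\end{lemma}

\begin{proof}
Both $L(A)$ and $L(B)$ contain $1$, and multiplication maps $L(A)\times L(B)$ to $L(AB)$. It suffices to show that each nonzero $z\in L(AB)$ has $O(|AB|^\epsilon)$ preimages $(x,y)$.

To a preimage attach the largest box $E$ with $E_v\le A_v/|x|_v$ for all $v$. It is effective, and $E_v\le A_vB_v/|z|_v$. By the product formula $|E|\le|AB|$. Moreover $|E|_{\rm fin}$ divides the positive integer
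\[
\prod_{v\nmid\infty}\left(A_vB_v/|z|_v\right)^{d_v}\le|AB|\,.
\]
Lemma \ref{lem:few} leaves $O(|AB|^\epsilon)$ possibilities for $E$. If $x$ and $x'$ give the same $E$, then $x/x'$ lies in $L(2\cdot\one)$, which has $O(1)$ elements.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Implied constants in this section, and the constants $c,c',c''$, depend only on the degrees involved, $w$ and $\epsilon$. The value of $\epsilon$ may change from line to line. A \emph{maximal subfield} of $k$ means a maximal proper subfield containing $K$.

The induction has two steps. The first shrinks a box until its size is accounted for by a subfield. The subfield is allowed to depend on the box.

\begin{lemma}\label{lem:shrink}
Let $k\ne K$ be a finite extension of $K$, and let $d=[k:\Q]$. Then
\[
\sum_{|B|\le H}h(B)^w\ll H^\epsilon\sum_F\ \sum_{|A|\le2^dH}\left(\frac H{|A|}\right)^{w+\iota}h(A_F)^w\,,
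\]
where $A$ and $B$ run over the admissible generating boxes on $k$, and $F$ runs over the maximal subfields of $k$.
\end{lemma}

\begin{proof}
Suppose first that $\iota=0$. Given $B$, choose a minimal generating box $A\le B$. It is integral. We claim that
\begin{equation}\label{eq:minimal}
h(A)\ll h(A_F)\quad\text{for some maximal subfield }F\,.
\end{equation}
If $A=\one$, then $h(A)\ll1$ and any $F$ will do. Otherwise halve one radius that exceeds $1$, to obtain an effective box $A'$. It is not generating, so $L(A')\subset F$ for some $F$. Then $h(A)\ll h(A')\le h(A_F)$ by Lemma \ref{lem:cover}, which proves \eqref{eq:minimal}. The same lemma now gives $h(B)\ll(H/|A|)h(A_F)$. By Lemma \ref{lem:few} there are only $O(H^\epsilon)$ boxes $B$ in all, and the result follows.

Now suppose that $\iota=1$. Here we shrink all the infinite radii together and then rescale. Given $B$, let $j\ge0$ be the largest integer such that the ratios of nonzero elements of $L(2^{-j}B)$ generate $k$ over $K$. It exists because $1\in L(B)$, while $L(2^{-j}B)=\{0\}$ for large $j$. Put $T=2^{jd}$.

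Let $S_B$ be the set of nonzero elements of $L(2^{-j-1}B)$. If that set is empty, let $S_B$ instead consist of one nonzero element of $L(2^{-j}B)$. In either case the ratios of elements of $S_B$ lie in a maximal subfield $F$, and we fix one. Lemma \ref{lem:cover} gives
\begin{equation}\label{eq:S}
h(B)\ll T\cdot\#S_B\,.
\end{equation}

For $s\in S_B$, let $A$ be the smallest box with $A_v\ge(2^{-j}B)_v/|s|_v$ for all $v$. It is effective because $s\in L(2^{-j}B)$, and generating because $L(A)\supset s^{-1}L(2^{-j}B)$. The product formula gives $T|A|\le2^dH$. We also have
\[
s^{-1}S_B\subset L(A)\cap F\,,\qquad s^{-1}L(B)\subset L(2^jA)\subset s^{-1}L(2B)\,.
\]
With \eqref{eq:S} and Lemma \ref{lem:cover}, these inclusions show that
\begin{equation}\label{eq:compare}
h(B)\le h(2^jA)\ll h(B)\ll T\,h(A_F)\,.
\end{equation}

By \eqref{eq:S},
\[
\sum_Bh(B)^w=\sum_B\sum_{s\in S_B}\frac{h(B)^w}{\#S_B}\ll\sum_B\sum_{s\in S_B}T\,h(B)^{w-1}\,.
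\]
Group the pairs $(B,s)$ by the triple $(F,A,j)$ that they produce. The box $B$ is determined by $A$, $j$ and $s$, and $s^{-1}\in L(2^jA)$ because $1\in L(B)$. So a triple comes from at most $h(2^jA)$ pairs. By \eqref{eq:compare}, its contribution is
\[
\ll T\,h(2^jA)^w\ll T^{w+1}h(A_F)^w\,.
\]
Summing over those $j$ with $T\le2^dH/|A|$ completes the proof.
\end{proof}

The second step sums over all extensions of a fixed subfield. It is the only place where a bound on the degree of a step is used.

\begin{lemma}\label{lem:fiber}
Let $C$ be an effective box on a number field $F$, and let $2\le r\le w$. Then
\[
\sum_{(k,A)}h(A_F)^w\ll|C|^\epsilon\,h(C)^w\,,
\]
where $k/F$ runs over the extensions of degree $r$ with no proper intermediate field, and $A$ runs over the effective boxes on $k$ with $\Nm A=C$ and $L(A)\not\subset F$.
\end{lemma}

\begin{proof}
The box $M=A_F$ satisfies $\one\le M\le C$, so it has $O(|C|^\epsilon)$ possible values by Lemma \ref{lem:few}. By the same lemma, each field $k$ carries $O(|C|^\epsilon)$ effective boxes of norm $C$. Fix $M$, and let $\nu$ be the number of fields $k$ that occur with $A_F=M$. It is enough to prove that $\nu\,h(M)^w\ll|C|^\epsilon h(C)^w$.

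For each such $k$ choose $A$ and an element $\theta\in L(A)\setminus F$. The $h(M)$ elements $\theta+a$ with $a\in L(M)$ lie in $L(2A)$, and each generates $k$ over $F$. Their minimal polynomials over $F$ are distinct, since their traces are distinct. Write one of these polynomials as $x^r+e_1x^{r-1}+\cdots+e_r$.

At a place $u$ of $F$, the absolute values of its roots are bounded by the numbers $(2A)_v$ for $v\mid u$, each repeated $[k_v:F_u]$ times. The corresponding $r$ numbers $A_v$ have product $C_u$, and each is at least $M_u\ge1$. A product of fewer than $r$ of them is therefore at most $C_u/M_u$. Hence
\[
e_1,\dots,e_{r-1}\in L(4^rCM^{-1})\,,\qquad e_r\in L(4^rC)\,.
\]
One polynomial accounts for at most $r$ fields. Using Lemma \ref{lem:cover} to remove the factors $4^r$, we get
\[
\nu\,h(M)\ll h(CM^{-1})^{r-1}h(C)\,.
\]
Lemma \ref{lem:product} gives $h(CM^{-1})h(M)\ll|C|^\epsilon h(C)$, so
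\[
\nu\,h(M)^r\ll|C|^\epsilon h(C)^r\,.
\]
Finally multiply by $h(M)^{w-r}\le h(C)^{w-r}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We induct on $n$. If $n=1$ then $k=K$. There are $O(H^{\iota+\epsilon})$ boxes by Lemma \ref{lem:few}, and each has $h(B)\ll H$ by Lemma \ref{lem:cover}.

Let $n>1$. We first check that generation passes to subfields: there is a constant $c\in2^\Z$, $c\ge1$, such that if $A$ is generating on $k$ and $K\subset F\subset k$, then $c\,\Nm A$ is generating on $F$.

To see this, choose at most $n$ elements of $L(A)$ that generate $k$. Some linear combination $\beta$ of them, with integer coefficients in $[0,n^2]$, takes distinct values under the $n$ embeddings of $k$ over $K$. Indeed, a product of $\binom n2$ nonzero linear forms cannot vanish on this whole grid. Thus $k=K(\beta)$. The coefficients of the minimal polynomial of $\beta$ over $F$ lie in $L(c\,\Nm A)$ for a suitable $c$, because $A$ is effective. If $F_0\subset F$ is the field that they generate over $K$, then $[k:F_0]=[F_0(\beta):F_0]\le[k:F]$. So $F_0=F$, as required.

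Now apply Lemma \ref{lem:shrink} to each field $k$ in $\Sigma_n(H)$, and collect the terms by $F$ and $C=\Nm A$. The degree $r=[k:F]$ is at most $m(k/K)\le w$, and $L(A)\not\subset F$ since $A$ is generating. Lemma \ref{lem:fiber} therefore gives
\[
\Sigma_n(H)\ll H^\epsilon\sum_{\substack{r\mid n\\ r\ge2}}\ \sum_{\substack{[F:K]=n/r\\ m(F/K)\le w}}\ \sum_C\left(\frac H{|C|}\right)^{w+\iota}h(C)^w\,,
\]
where $C$ runs over admissible boxes on $F$ such that $|C|\le c'H$ and $cC$ is generating. We have $h(C)\le h(cC)$. By the induction hypothesis, the terms with a given $r$ and $Y\le|C|<2Y$ sum to at most
\[
(H/Y)^{w+\iota}\,\Sigma_{n/r}(c''Y)\ll H^{w+\iota}Y^\epsilon\,.
\]
Summing over the powers of two $Y\le c'H$ proves the theorem.
\end{proof}

\section{Proofs of the Corollaries}\label{sec:cor}

We begin by restating Theorem \ref{thm:main} for points. For $\alpha\in\overline K{}^N$ put
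\[
\mathcal M(\alpha)=\prod_v\max(1,|\alpha_1|_v,\dots,|\alpha_N|_v)^{d_v}\,,
\]
the product being over the places of $K(\alpha)$.

\begin{corollary}\label{cor:points}
Let $n,N,m\ge1$. The number of $\alpha\in\overline K{}^N$ with $[K(\alpha):K]=n$, $m(K(\alpha)/K)\le m$ and $\mathcal M(\alpha)\le H$ is $O(H^{\max(m,N)+1+\epsilon})$. The number of these whose coordinates are algebraic integers is $O(H^{\max(m,N)+\epsilon})$.
\end{corollary}

\begin{proof}
Let $B$ be the smallest effective box on $K(\alpha)$ with $\alpha\in L(B)^N$. It is generating, it satisfies $|B|\ll H$, and it is integral if the coordinates are. At most $h(B)^N$ points give the same box. Apply Theorem \ref{thm:main} with $w=\max(m,N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro}]
Let $\theta$ be a root of an irreducible $f\in\Z[x]$ of content $1$. Then $\mathcal M(\theta)$ is the Mahler measure of $f$, which is at most $\sqrt{n+1}\,\|f\|$. Apply Corollary \ref{cor:points} with $K=\Q$, $N=1$ and $m=m(G)$. In the non-monic case it remains to sum $(H/a)^{m(G)+1+\epsilon}$ over the possible contents $a\ge1$, which changes only the constant.
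\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:schmidt}]
Apply Corollary \ref{cor:points} with $m=n$ on each of the $N+1$ standard affine charts. The lower bound is in \eqref{eq:schmidt}.
\end{proof}

For lower bounds we use Hilbert's irreducibility theorem in the following form \cite[Proposition 3.3.5 and \S3.6]{Ser}. Let $f\in\Z[t_1,\dots,t_s][x]$ be monic and separable in $x$, and call $t\in\Z^s$ \emph{exceptional} if the specialization at $t$ is inseparable or has a smaller Galois group. Then, for every $\delta>0$, the exceptional points lie in a set of residue classes, to some modulus, of density less than $\delta$.

\begin{lemma}\label{lem:monodromy}
For $m_1,\dots,m_l\ge2$ there is a monic $\phi\in\Z[x]$ such that $\phi(x)-y$ has Galois group $S_{m_1}\wr\cdots\wr S_{m_l}$ over both $\C(y)$ and $\Q(y)$.
\end{lemma}

\begin{proof}
This is a standard construction. Start from $\phi=x$ for $l=0$. Suppose that $\phi_0$ realizes $W_0=S_{m_2}\wr\cdots\wr S_{m_l}$, and put $\psi=x^{m_1}-m_1x+a$ and $\phi=\phi_0\circ\psi$, with $a\in\Z$. Over either field, the group of $\phi(x)-y$ lies in $S_{m_1}\wr W_0$ and maps onto $W_0$. So it is enough to work over $\C(y)$.

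The critical points of $\psi$ are simple and have distinct critical values. Its monodromy group is thus transitive and generated by transpositions, so it is $S_{m_1}$. For large $a$, the images under $\phi_0$ of these critical values are distinct and are not critical values of $\phi_0$. The local monodromy of $\phi$ at such an image is a single transposition inside one block. The stabilizer of that block acts on it as $S_{m_1}$, and the blocks are permuted transitively. Hence the conjugates of the transposition generate the whole base group.
\end{proof}

For a number field $F$, let $\Gal(F)$ denote the Galois group of its normal closure, acting on the embeddings of $F$.

\begin{lemma}\label{lem:generic}
Let $\phi$ be as in Lemma \ref{lem:monodromy}, with group $W$; we allow $\phi=x$. Let $F$ have integral basis $b_1,\dots,b_r$, and put $g=y^m+\sum_{i<m}\sum_jt_{ij}b_jy^i$. Then $(\Nm_{F/\Q}\,g)(\phi(x))$ has Galois group $W\wr S_m\wr\Gal(F)$ over $\Q(t_{ij})$.
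\end{lemma}

\begin{proof}
The group lies in this wreath product and maps onto $\Gal(F)$. Over $\overline\Q$, the non-leading coefficients of the $r$ conjugates of $g$ are independent linear forms in the $t_{ij}$. Their $rm$ roots $y_\mu$ are therefore algebraically independent, and generate an extension with group $S_m^r$. The splitting fields of the polynomials $\phi(x)-y_\mu$ involve independent variables, so they are linearly disjoint over $\overline\Q(y_1,\dots,y_{rm})$. Thus the group over $\overline\Q(t_{ij})$ is the whole base group $(W\wr S_m)^r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:wreath}]
In a wreath product of transitive groups, a block that meets two of the defining blocks is a union of defining blocks. By induction, the only block systems of $G$ are the evident ones. So $m(G)=m$, and Theorem \ref{thm:intro} gives the upper bound.

For the lower bound write $G=W\wr S_m\wr W'$, where $W$ and $W'$ are possibly trivial iterated wreath products. Lemma \ref{lem:monodromy} and Hilbert's theorem provide $\phi$ with group $W$ and a field $F$ with $\Gal(F)=W'$, say of degree $r$. In Lemma \ref{lem:generic}, specialize to integers $|t_{ij}|\le cH^{1/r}$ with $c>0$ small. This gives $\gg H^m$ choices of $g$, and the resulting polynomials $f$ have $\|f\|\le H$. A proportion tending to $1$ of them have group $G$. Each $f$ determines $\Nm_{F/\Q}\,g$, which has boundedly many monic factors, so each $f$ arises $O(1)$ times.
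\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:solvable}]
The roots of $f$ are constructible exactly when $\Gal(f)$ is a $2$-group. Maximal subgroups of $2$-groups have index $2$, so $m(G)=2$ in this case. Maximal subgroups of solvable groups have prime power index, and the indices in the definition of $m(G)$ divide $n$. So $m(G)\le q$ for solvable $G$. The upper bounds follow from Theorem \ref{thm:intro}. The lower bounds follow from Corollary \ref{cor:wreath} for the groups $S_2\wr\cdots\wr S_2$, $S_3\wr S_2$ and $S_4\wr S_3$.
\end{proof}

\section{Proof of Theorem \ref{thm:asymp}}\label{sec:asymp}

If $G$ is imprimitive, then $m(G)$ is a proper divisor of $n$, so $m(G)\le n/p$. Theorem \ref{thm:intro}, and Corollary \ref{cor:wreath} for $S_{n/p}\wr S_p$, give the first assertion. From now on $n\ne p^2$, so that $m=n/p>p$, and $K=\Q$.

Let $f$ be counted by $P_n^{\rm imp}(H)$, with root $\theta$. Choose a minimal subfield $k\ne\Q$ of $\Q(\theta)$, of degree $r$, and put $e=n/r\ge2$. Then $f=\Nm_{k/\Q}\,g$, where $g\in\OO_k[x]$ is the minimal polynomial of $\theta$ over $k$. It has degree $e$, and its coefficients generate $k$. Recall Gelfond's inequality: $\|g_1\cdots g_r\|\asymp\prod\|g_i\|$ for polynomials of bounded degree. It shows that the smallest effective box $B$ containing the coefficients of $g$ is an integral generating box with $|B|\le cH$, where $c=c(n)$.

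\medskip
\textbf{Step 1: a bound uniform in $k$.} We repeat the argument of Section \ref{sec:proof} without the losses $H^\epsilon$. Choose a minimal generating box $A\le B$. List its radii at the $r$ complex embeddings as $A_1\ge\cdots\ge A_r\ge1$. The only proper subfield of $k$ is $\Q$, so \eqref{eq:minimal} gives $h(A)\ll A_r$. Put $\lambda=1+\log(cH/|A|)$. There are $O(\lambda^{r-1})$ boxes $B\ge A$ for each value of $|B|\le cH$. By Lemma \ref{lem:cover}, the number of $g$ belonging to a given pair $(k,A)$ is therefore at most
\[
\sum_Bh(B)^e\ll\left(\frac{A_rH}{|A|}\right)^e\lambda^{r-1}\,.
\]

Next we count the pairs $(k,A)$ with given radii. Take an irrational element of $L(A)$ and translate it by the integers of absolute value at most $A_r$. We obtain at least $A_r$ distinct minimal polynomials, each with $i$-th coefficient $O(A_1\cdots A_i)$. So there are
\[
\ll A_r^{-1}\prod_{j=1}^rA_j^{r+1-j}
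\]
such pairs. The total contribution of the fields of degree $r$ is thus
\begin{equation}\label{eq:sum}
\ll H^e\sum_{\substack{A_1\ge\cdots\ge A_r\ge1\\ A_1\cdots A_r\le cH}}\lambda^{r-1}\prod_{j=1}^{r-1}A_j^{r+1-j-e}\,,
\end{equation}
where the $A_j$ are powers of $2$. There are three cases.
\begin{itemize}
\item If $e>r$, all the exponents are negative. Since $A_r\le A_1$, the sum of the products converges, and \eqref{eq:sum} is $O(H^e(\log H)^{r-1})$.
\item If $e=r$, no exponent is positive, and \eqref{eq:sum} is $O(H^{r+\epsilon})$.
\item If $e<r$, the product equals $|A|^{r-e}A_r^{e-r}\prod_{j=2}^{r-1}A_j^{1-j}$. For fixed $|A|$ the sum over $A_2,\dots,A_r$ converges. The sum over $|A|$ is dominated by $|A|\asymp H$, and \eqref{eq:sum} is $O(H^r)$.
\end{itemize}
If $r\ne p$, then either $\max(r,e)<m$, or $r=m$ and $e=p<r$. So the fields of degree other than $p$ contribute $O(H^m)$.

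For $r=p$ we are in the first case. Only finitely many fields of degree $p$ have a generating box of bounded volume. Taking a tail of the convergent sum, we find for each $\delta>0$ a finite set of fields of degree $p$ such that all the others together contribute at most $\delta H^m(\log H)^{p-1}$.

\medskip
\textbf{Step 2: a fixed field.} Fix $k$ of degree $p$. Implied constants may now depend on $k$. If $k$ has a complex place, there are $O((\log H)^{p-2})$ integral boxes of each volume up to $cH$. Hence $k$ contributes $O(H^m(\log H)^{p-2})$.

Let $k$ be totally real. Identify $\R^m$ with the real polynomials of degree less than $m$. The monic $g\in\OO_k[x]$ of degree $m$ with $\|\Nm_{k/\Q}\,g\|\le H$ correspond to the points of the lattice $\OO_k^m$, of covolume $\disc(k)^{m/2}$, in
\[
R_H=\Big\{(g_1,\dots,g_p)\in(\R^m)^p : \Big\|\prod_i(x^m+g_i)\Big\|\le H\Big\}\,.
\]
Partition $R_H$ according to the smallest integral box $B$ that contains a point. Then $|B|\ll H$, and there are $O((\log H)^{p-1})$ boxes of each volume.

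Fix a modulus $q$. By Dirichlet's unit theorem, multiplication by a suitable unit carries the piece belonging to $B$ into a cube of side $O(|B|^{1/p})$. This map preserves volume and permutes the cosets of $q\OO_k^m$. The image is semialgebraic of bounded complexity. Davenport's lemma \cite{Dav} says that such a subset of a cube of side $Y\ge1$ in $\R^s$ contains $\vol/\text{covolume}+O(Y^{s-1})$ points of any translate of a fixed lattice. Summing over $B$, we find that each coset of $q\OO_k^m$ has
\begin{equation}\label{eq:lattice}
\frac{\vol(R_H)}{q^{mp}\,\disc(k)^{m/2}}+O_q\left(H^{m-1/p}(\log H)^{p-1}\right)
\end{equation}
points in $R_H$.

To evaluate the volume, write $g_i=\rho_i\omega_i$ in polar coordinates. Counting boxes shows that the part of $R_H$ where some $\rho_i\le\log H$ has volume $O(H^m(\log H)^{p-2}\log\log H)$. On the rest, Gelfond's inequality gives
\[
\Big\|\prod_i(x^m+g_i)\Big\|=(1+o(1))\,\rho_1\cdots\rho_p\,\|\omega_1\cdots\omega_p\|
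\]
uniformly, with $\|\omega_1\cdots\omega_p\|\asymp1$. For $Y\asymp H$ we have
\[
\int_{\substack{\rho_i\ge\log H\\ \rho_1\cdots\rho_p\le Y}}\prod_i\rho_i^{m-1}\,d\rho_i\sim\frac{Y^m(\log H)^{p-1}}{m\,(p-1)!}\,.
\]
Hence $\vol(R_H)\sim\gamma H^m(\log H)^{p-1}$.

\medskip
\textbf{Step 3: conclusion.} By \eqref{eq:lattice}, the polynomials $g$ are equidistributed to every modulus. Lemma \ref{lem:generic} with $\phi=x$ and Hilbert's theorem then show that all but $o(H^m(\log H)^{p-1})$ of them have a norm $f$ with Galois group $S_m\wr\Gal(k)$. This group is transitive and has exactly one nontrivial block system. So such an $f$ determines $k$ up to isomorphism, and comes from exactly $|\Aut(k)|$ polynomials $g\in\OO_k[x]$. The isomorphism class of $k$ therefore contributes
\[
\left(\frac{\gamma\,\disc(k)^{-m/2}}{|\Aut(k)|}+o(1)\right)H^m(\log H)^{p-1}\,.
\]
Sum this over a finite set of fields. The upper bound in Step 1 shows that the series defining $c_n$ converges, and the tail estimate in Step 1 gives the asymptotic formula. \qed

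\section{Remarks on Possible Generalizations}\label{sec:remarks}

Theorem \ref{thm:intro} sees only the degrees of the primitive steps of $G$, and not their Galois groups. It says nothing new about a primitive group, and it need not be sharp when the steps have small groups: for $A_3$ it gives the exponent $3$ in place of $1$. The loss occurs in Lemma \ref{lem:fiber}, where we count all polynomials of degree $r$ with coefficients in the given boxes. For a fixed $w<r$, the proof of Theorem \ref{thm:main} would allow steps of degree $r$ with a prescribed primitive group, provided that the lemma held for such steps. Doing this for the primitive solvable groups would improve Corollary \ref{cor:solvable}(b).

We have not determined the power of $\log H$ in Corollary \ref{cor:wreath}, nor in Theorem \ref{thm:asymp} when $n=p^2$ with $p$ odd. The examples $D_4$ and $S_m\wr S_2$ show that the factor $H^\epsilon$ cannot simply be dropped.

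\appendix

\section{Appendix: Data}

The table lists exponents of $H$ in upper bounds for $P(G;H)$. The last column is the best value of \eqref{eq:old} over all block systems of $G$. The exponents in the ``new'' column are sharp up to $\epsilon$, by Corollary \ref{cor:wreath}.

\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
degree & $G$ & new & from \cite{Sch93,Wid11}\\
\hline
6 & $S_3\wr S_2$ or $S_2\wr S_3$ & 3 & 5\\
8 & $S_2\wr S_2\wr S_2$ & 2 & 6\\
8 & $S_4\wr S_2$ or $S_2\wr S_4$ & 4 & 6\\
9 & $S_3\wr S_3$ & 3 & 6\\
12 & $S_2\wr S_2\wr S_3$ & 3 & 7\\
16 & $S_4\wr S_4$ & 4 & 8\\
16 & Sylow $2$-subgroup of $S_{16}$ & 2 & 8\\
64 & Sylow $2$-subgroup of $S_{64}$ & 2 & 16\\
\hline
\end{tabular}
\end{center}

\end{document}
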